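\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem,hyperref}
\setlist[enumerate]{font=\normalfont}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{clm}{Claim}[thm]
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\holim}{holim}
\DeclareMathOperator{\CSP}{CSP}
\DeclareMathOperator{\PCSP}{PCSP}
\newcommand{\Z}{\mathbb Z}
\newcommand{\rel}[1]{\mathbb{#1}}
\newcommand{\cat}[1]{\langle #1\rangle}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Infinite Maltsev algebras]{Constraint satisfaction, free groups, and
infinite Maltsev algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We remove finiteness of the algebra from Bulatov's tractability theorem for
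Maltsev constraints. If a finite structure $\rel A$ maps homomorphically to a
structure $\rel D$, of any cardinality, which has a Maltsev polymorphism, then
the promise problem $\PCSP(\rel A,\rel D)$ is solvable in polynomial time. This
holds even when $\CSP(\rel D)$ is undecidable. Hence every finite promise CSP
with a Maltsev sandwich is tractable. The algorithm depends only on $\rel A$,
and it also works for all finite $\rel D$ with a Taylor polymorphism at once.
The main tool is a Chinese remainder theorem for lower central series in free
groups.
\end{abstract}

\maketitle

\section{Introduction}

By the Dichotomy Theorem of Bulatov \cite{bulatov} and Zhuk \cite{zhuk}, the
Constraint Satisfaction Problem (CSP) of a finite structure with a Taylor
polymorphism is solvable in polynomial time. Willard \cite{bridges} explained
the ``bridges'' in Zhuk's proof by means of centralizers and similarity, and he
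developed similarity in varieties with a weak difference term, with no
finiteness assumption \cite{similar}. Two basic families of such varieties are
the locally finite Taylor varieties and the Maltsev varieties. Since the algebra
behind Zhuk's linear equations survives in the infinite, one wants to know
whether tractability does.

Taken literally, it does not: a CSP whose relations are cosets in powers of a
free group can be undecidable (Remark~\ref{rem:undec}). The meaningful question
is the one which arises in promise constraint satisfaction \cite{bbko}. Suppose
$\rel A\to\rel D$ with $\rel A$ finite. The problem $\PCSP(\rel A,\rel D)$ asks
us to accept the finite structures which map to $\rel A$, and to reject those
which do not even map to $\rel D$. An algorithm for it also solves
$\PCSP(\rel A,\rel C)$ whenever $\rel D\to\rel C$, and $\rel D$ is then called a
\emph{sandwich}. Infinite sandwiches are indispensable, even for two-element
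$\rel A$ and $\rel C$ \cite{barto}. Do the identities satisfied by the
polymorphisms of a sandwich suffice for tractability?

In this paper we prove that the Maltsev identities do
(Corollary~\ref{cor:pcsp}):
\begin{quote}
\emph{If $\rel A$ is finite, $\rel A\to\rel D$, and $\rel D$ has a Maltsev
polymorphism, then $\PCSP(\rel A,\rel D)$ is solvable in polynomial time.}
\end{quote}
Nothing else is assumed about $\rel D$. In terms of Maltsev conditions
(Theorem~\ref{thm:main}), for each $N$ there is one polynomial-time test on
minor conditions of arity at most $N$ which accepts all the trivial ones, and
accepts only conditions that hold in every Maltsev variety and in every locally
finite Taylor variety.

For finite Maltsev $\rel D$, tractability is due to Bulatov; see
\cite{bulatov-dalmau}. For cosets in an abelian group it follows from linear
algebra over $\Z$, that is, from the affine integer programming relaxation (AIP)
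\cite{bbko}. We know of no earlier theorem that covers, say, cosets in powers of
a nonabelian free group. The closest recent work is Zhuk's universal algorithm
\cite{zhuk-univ}, which uses level $\lfloor |D|/2\rfloor$ of the AIP hierarchy
and whose treatment of nilpotent groups is joint with Barto and Kompatscher.
Bodirsky \cite{bodirsky} replaced the hierarchy by a computation in finite
nilpotent groups, obtaining time $|D|^{O(|D|)}$ times a polynomial. These
algorithms are tuned to $|D|$. Ours does not refer to $\rel D$ at all.

Willard's results suggest the shape of the proof. By
\cite[Lemmas 4.15 and 6.2]{bridges}, a good bridge identifies the quotients of
its two algebras by the relevant centralizers. Thus hidden linear equations live
over a common quotient. In a free group there is no chief series along which to
find these equations. Instead, we list the common quotients of the finite
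generating sets, solve a nilpotent problem of bounded class over each point of
each quotient, and glue the answers into an exact solution.

Section~\ref{sec:defs} collects definitions and known results. The Chinese
remainder theorem needed for gluing is proved in Section~\ref{sec:crt}, and the
gluing is done in Section~\ref{sec:glue}. Section~\ref{sec:alg} contains the
algorithm, and Section~\ref{sec:main} the main results. We do not settle the
question for arbitrary infinite Taylor sandwiches.

\section{Definitions and helpful results}\label{sec:defs}

Our terminology for algebras and varieties is that of \cite{bridges}. In
particular, Taylor terms are idempotent, and a \emph{Maltsev} term is one
satisfying $p(x,x,y)\approx y\approx p(y,x,x)$. Relational structures have
finite signatures. We write $[n]=\{1,\dots,n\}$. The lower central series of a
group $\Gamma$ is $\gamma_1\Gamma=\Gamma$,
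$\gamma_{j+1}\Gamma=[\gamma_j\Gamma,\Gamma]$.

\begin{df}[cf.\ \cite{bbko}]
A \emph{minor condition} $\Sigma$ consists of a finite directed multigraph, a
finite non-empty set $S_v$ of \emph{letters} for each vertex $v$, and a map
$\pi_e:S_u\to S_v$ for each edge $e:u\to v$. Its \emph{arity} is
$\max_v|S_v|$.
\begin{enumerate}
\item A \emph{labelling} is a choice of letters $s_v\in S_v$ with
$\pi_e(s_u)=s_v$ for all edges $e:u\to v$. If one exists, $\Sigma$ is
\emph{trivial}.
\item $\Sigma$ \emph{holds} in a variety if there are idempotent terms $t_v$ in
the variables $S_v$ such that the variety satisfies $\pi_e(t_u)\approx t_v$ for
all edges $e:u\to v$. Here $\pi_e$ acts by renaming variables.
\item $\Sigma$ is \emph{arc consistent} if every $\pi_e$ is surjective.
\end{enumerate}
\end{df}

A \emph{subcondition} is obtained by shrinking the sets $S_v$ and restricting
the maps. To \emph{enforce arc consistency}, we repeatedly remove letters whose
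image under some $\pi_e$ has been removed, and letters which have no remaining
preimage under some $\pi_e$. To \emph{delete} some letters means to remove them
and then enforce arc consistency. This preserves every labelling which does not
use those letters. All our algorithms reject when some $S_v$ becomes empty.

For a non-empty set $S$, let $F(S)$ be the free group on $S$. Let $G(S)$ be the
subgroup generated by all $x^{-1}y$ with $x,y\in S$, and let
\[
H(S)=\{x_1x_2^{-1}x_3\cdots x_{m-1}^{-1}x_m : m\text{ odd},\ x_i\in S\}.
\]
For any $x\in S$ we have $H(S)=xG(S)$, and $G(S)$ is a free factor of $F(S)$
with basis $\{x^{-1}y:y\neq x\}$. The set $H(S)$ is a \emph{heap}: it is closed
under $xy^{-1}z$. Note that $H(\{a\})=\{a\}$.

A map $\varphi:S\to H(T)$, and in particular a map $S\to T$, extends to a
homomorphism $F(S)\to F(T)$ which sends $H(S)$ into $H(T)$ and $G(S)$ into
$G(T)$. We denote the extension by $\varphi$ as well. If $L$ is normal in $G(S)$
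and $h,h'\in H(S)$, then $h\equiv h'\pmod L$ means $h^{-1}h'\in L$. This is a
congruence of the heap $H(S)$. Hence two homomorphisms into $H(S)$ which agree
modulo $L$ on generators agree modulo $L$ everywhere.

For a map $\ell:S\to T$, let $K(\ell)$ be the kernel of $\ell:G(S)\to G(T)$.
From the bases just described, $K(\ell)$ is the normal closure in $G(S)$ of
$\{x^{-1}y:\ell(x)=\ell(y)\}$. Writing $\ker\ell$ for the equivalence relation
which $\ell$ induces on $S$, we get
\begin{equation}\label{eq:join}
\ker\ell''=\ker\ell\vee\ker\ell'\quad\Longrightarrow\quad
K(\ell'')=K(\ell)K(\ell').
\end{equation}

\begin{df}
A \emph{heap solution} of $\Sigma$ is a choice of elements $f_v\in H(S_v)$ with
$\pi_e(f_u)=f_v$ for all edges $e:u\to v$.
\end{df}

The terms in the next proof are the Catalan terms of \cite{bgjlw}; a
construction of this kind also underlies Sipacheva's work on compact Maltsev
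spaces \cite{sipacheva}. We include the argument for completeness.

\begin{lm}[essentially \cite{bgjlw}]\label{lm:catalan}
A minor condition with a heap solution holds in every variety with a Maltsev
term.
\end{lm}

\begin{proof}
Let $p$ be a Maltsev term. For words of odd length define terms by
$\cat{x_1}=x_1$ and $\cat{x_1\cdots x_m}=\cat{y_2\cdots y_{m-1}}$, where
\[
y_i=\begin{cases}
p(\cat{x_1\cdots x_{i-1}},\,x_i,\,\cat{x_{i+1}\cdots x_m})&\text{if $i$ is even},\\
p(\cat{x_1\cdots x_i},\,x_i,\,\cat{x_i\cdots x_m})&\text{if $i$ is odd}.
\end{cases}
\]
We show by induction on $m$ that if $x_j=x_{j+1}$, then removing these two
letters does not change the term operation. For $m=3$ these are the Maltsev
identities. Let $m\geq5$, and let $y'_2,\dots,y'_{m-3}$ be the terms attached to
the shortened word.

If $2\leq j\leq m-2$, the inductive hypothesis gives $y_j\approx y_{j+1}$,
$y_i\approx y'_i$ for $i<j$, and $y_i\approx y'_{i-2}$ for $i>j+1$. If $j=1$, it
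gives $y_2\approx\cat{x_3\cdots x_m}\approx y_3$ and $y_i\approx y'_{i-2}$ for
$i>3$. The case $j=m-1$ is symmetric. In every case one more use of the
hypothesis yields $\cat{y_2\cdots y_{m-1}}\approx\cat{y'_2\cdots y'_{m-3}}$.

Thus the idempotent term operation $\cat{x_1\cdots x_m}$ depends only on the
element $x_1x_2^{-1}\cdots x_m$ of the free group. The construction commutes
with renaming variables, so it turns a heap solution into the required terms.
\end{proof}

The \emph{Magnus expansion} $\mu$ is the homomorphism from $F(S)$ to the units
of the ring of noncommutative integer power series in $S$ given by
$x\mapsto 1+x$. An element $g$ lies in $\gamma_jF(S)$ if and only if $\mu(g)-1$
has no terms of degree less than $j$ \cite[Chapter 5]{mks}. As $G(S)$ is a
retract of $F(S)$, for $h,h'\in H(S)$ we obtain
\begin{equation}\label{eq:magnus}
h\equiv h'\pmod{\gamma_jG(S)}\iff
\mu(h),\mu(h')\text{ agree in degrees}<j.
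\end{equation}

The last result of this section is needed only for locally finite Taylor
varieties. A tuple $(U_1,\dots,U_m)$ of words is a \emph{palette tuple} if, for
every letter $a$ occurring in it, some $U_i$ consists only of $a$'s.

\begin{thm}[{Zhuk \cite[Corollary 5.32]{zhuk-univ};
see \cite[Theorem 3.2]{bodirsky}}]\label{thm:palette}
Let $\mathbf A$ be an idempotent Taylor algebra of finite size $b$, and let $P$
be the product of the primes not exceeding $b$. Let $m\geq1$ and $k>1$ with
$k\equiv1\pmod P$. Then $\mathbf A$ has an $mk$-ary term $t$ such that
\[
t(U_1,\dots,U_m)=t(U'_1,\dots,U'_m)
\]
for all palette tuples of words in $A^k$ with the following properties: for each
$i$, the words $U_i,U'_i$ contain the same letters, and every word of length at
most $b/2$ occurs equally often, modulo $P$, as a scattered subword of $U_i$ and
of $U'_i$.
\end{thm}

\section{A Chinese remainder theorem for free groups}\label{sec:crt}

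Three cosets of normal subgroups can meet pairwise and have no common element.
In this section we show that, in a free group, pairwise compatibility suffices
if it holds deep enough in the lower central series. The proof uses simplicial
groups, for which we refer to \cite{curtis-survey}. The idea of relating
intersections of normal subgroups to homotopy groups comes from Wu \cite{wu} and
Ellis and Mikhailov \cite{ellis-mikhailov}. Only Theorem~\ref{thm:crt} is used
in later sections.

We regard a group as a constant simplicial group, and we apply $\gamma_d$ in
each dimension. A surjection of simplicial groups is a fibration, so short exact
sequences give long exact sequences of homotopy groups. A simplicial group is
\emph{levelwise free} if it is a free group in each dimension.

\begin{prp}\label{prp:curtis}
Let $E,E'$ be levelwise free simplicial groups.
\begin{enumerate}
\item\label{it:we} A weak equivalence $E\to E'$ induces a weak equivalence
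$\gamma_dE\to\gamma_dE'$ for every $d$.
\item\label{it:curtis} \textup{(Curtis \cite{curtis})} If $\pi_0E=1$, then
$\pi_q(\gamma_{2^n}E)=1$ for all $q<n$.
\end{enumerate}
\end{prp}

\begin{proof}
\eqref{it:we} is standard. The homotopy groups of $E^{\rm ab}$ are the homology
groups of the classifying space of $E$, shifted by one. So
$E^{\rm ab}\to E'^{\rm ab}$ is a weak equivalence of simplicial free abelian
groups, and hence a homotopy equivalence. The quotient
$\gamma_jE/\gamma_{j+1}E$ is the $j$-th free Lie power of $E^{\rm ab}$, and
functors applied levelwise preserve homotopy equivalences. Now induct on $d$,
using the five lemma.

Curtis proves \eqref{it:curtis} when the bases can be chosen closed under
degeneracies. Every simplicial group receives a weak equivalence from such a
group, so \eqref{it:we} gives the stated form.
\end{proof}

Let $J$ be a finite non-empty set, and let $(D_A)$ be a diagram of simplicial
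groups indexed by the non-empty subsets of $J$, with maps $D_A\to D_{A'}$ for
$A\subseteq A'$. Write $\holim_JD_A$ for its homotopy limit. We use the
following standard facts; see \cite{munson-volic}.
\begin{enumerate}[label=(H\arabic*)]
\item\label{H1} If every $D_A$ is a constant simplicial group, then the homotopy
limit is the ordinary limit.
\item\label{H2} If $J=J'\cup\{\beta\}$ with $\beta\notin J'\neq\varnothing$,
then $\holim_JD_A$ is the homotopy pullback of
\[
D_{\{\beta\}}\longrightarrow\holim_{J'}D_{A\cup\{\beta\}}
\longleftarrow\holim_{J'}D_A.
\]
\item\label{H3} A map of diagrams which is $n$-connected at every $A$ induces an
$(n-|J|+1)$-connected map of homotopy limits. If $n\geq|J|$, it is therefore
bijective on $\pi_0$.
\end{enumerate}
(Fact \ref{H3} follows from \ref{H2}, since a homotopy pullback loses at most
one degree of connectivity.)

\begin{thm}\label{thm:crt}
Suppose $G$ is a free group, $L_1,\dots,L_r$ are normal subgroups of $G$, and
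$c\geq1$. Let $d=2^{rc}$. If $g_1,\dots,g_r\in G$ satisfy
\[
g_i\equiv g_j\pmod{\gamma_d(L_iL_j)}\qquad\text{for all }i,j,
\]
then there exists $g\in G$ with $g\equiv g_i\pmod{\gamma_cL_i}$ for all $i$.
\end{thm}

\begin{proof}
We list each subgroup $c$ times. Let $I=[r]\times[c]$ and $n=|I|=rc$. For
$\alpha=(i,t)\in I$ put $L_\alpha=L_i$ and $g_\alpha=g_i$. For $A\subseteq I$
put $L_A=\prod_{\alpha\in A}L_\alpha$.

Let $X_\alpha$ ($\alpha\in I$) be disjoint sets, with $X_\alpha$ a copy of the
set $L_\alpha$, and let $X$ be their union. Attaching cells to the constant
simplicial group $F(X)$, we factor the evident map $F(X)\to G$ as
\[
F(X)\longrightarrow E\stackrel{\eps}{\longrightarrow}G,
\]
where $\eps$ is a surjective weak equivalence and each $E_q$ is free on a basis
containing $X$. All faces and degeneracies fix $X$ pointwise.

Let $K_A$ be the normal closure of $\bigcup_{\alpha\in A}X_\alpha$ in $E$, and
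write $K_\alpha$ for $K_{\{\alpha\}}$. In each dimension, $K_A$ is the kernel of
the retraction $\rho_A$ which kills these basis elements and fixes the others.
So $E/K_A$ is levelwise free. Also $\eps(K_A)=L_A$. For non-empty
$J\subseteq I$ put
\[
R_J=\eps\Bigl(\,\bigcap_{\alpha\in J}(K_\alpha)_0\Bigr),
\]
a normal subgroup of $G$.

\begin{clm}\label{clm:limit}
The natural map $G=\pi_0E\to\pi_0\holim_JE/K_A$ is onto, with kernel $R_J$.
\end{clm}

\begin{proof}[Proof of Claim~\ref{clm:limit}]
We show by induction on $|J|$ that for every $C\subseteq I$ the map
\[
E\Big/\bigcap_{\alpha\in J}K_{C\cup\{\alpha\}}\longrightarrow
\holim_JE/K_{C\cup A}
\]
is a weak equivalence. The claim follows on taking $C=\varnothing$.

The case $|J|=1$ is clear. Let $J=J'\cup\{\beta\}$ as in \ref{H2}, and put
$C'=C\cup\{\beta\}$ and $U=\bigcap_{\alpha\in J'}K_{C\cup\{\alpha\}}$. Then
\[
UK_{C'}=\bigcap_{\alpha\in J'}K_{C'\cup\{\alpha\}}.
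\]
Indeed, if $z$ belongs to the right side, then $\rho_{C'}(z)$ belongs to
$K_\alpha$ for every $\alpha\in J'$, and $z\equiv\rho_{C'}(z)\pmod{K_{C'}}$. The
other inclusion is obvious. Now $E/(U\cap K_{C'})$ is the pullback of
\[
E/K_{C'}\longrightarrow E/UK_{C'}\longleftarrow E/U.
\]
Both maps are surjective, so this is a homotopy pullback. Apply \ref{H2} and the
inductive hypothesis for $(J',C)$ and $(J',C')$.
\end{proof}

\begin{clm}\label{clm:deep}
If $J=\{i\}\times[c]$, then $R_J\subseteq\gamma_cL_i$.
\end{clm}

\begin{proof}[Proof of Claim~\ref{clm:deep}]
We work in dimension $0$, and write $K=K_J$. This group is generated by the
elements $w^{-1}xw$, where $x\in\bigcup_{\alpha\in J}X_\alpha$ and $w$ is a word
in the remaining basis elements. For $\alpha\in J$, the retraction
$\rho_\alpha=\rho_{\{\alpha\}}$ kills such a generator if $x\in X_\alpha$, and
otherwise fixes it.

Let $j<c$. The abelian group $\gamma_jK/\gamma_{j+1}K$ is generated by
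commutators of $j$ of these generators, and each such commutator is fixed by
some $\rho_\alpha$ with $\alpha\in J$. The retractions commute, so
$\prod_{\alpha\in J}(1-\rho_\alpha)$ annihilates $\gamma_jK/\gamma_{j+1}K$. But
this operator fixes the class of any element of $\gamma_jK$ which lies in every
$K_\alpha$, $\alpha\in J$. By induction on $j$ we get
$\bigcap_{\alpha\in J}K_\alpha\subseteq\gamma_cK$. Now apply $\eps$.
\end{proof}

Let $M_A=\eps^{-1}(L_A)$ and $N_A=\gamma_dM_A$. These are normal in $E$, and
$K_A\subseteq M_A$. Consider the maps of diagrams
\begin{equation}\label{eq:zigzag}
G/\gamma_dL_A\longleftarrow E/N_A\longrightarrow E/N_AK_A\longleftarrow E/K_A.
\end{equation}

\begin{clm}\label{clm:zigzag}
The first map in \eqref{eq:zigzag} is a weak equivalence, and the last is
$n$-connected.
\end{clm}

\begin{proof}[Proof of Claim~\ref{clm:zigzag}]
The surjection $M_A\to L_A$ has the same kernel as $\eps$, so it is a weak
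equivalence. Both groups are levelwise free by the Nielsen--Schreier theorem.
Hence $N_A\to\gamma_dL_A$ is a weak equivalence by
Proposition~\ref{prp:curtis}\eqref{it:we}, and the first assertion follows.

The last map is surjective with kernel $\gamma_d(M_A/K_A)$. The group $M_A/K_A$
is levelwise free, being a subgroup of $E/K_A$. It is connected, because
$\pi_0M_A=L_A=\eps(K_A)$. As $d=2^n$,
Proposition~\ref{prp:curtis}\eqref{it:curtis} shows that the kernel has no
homotopy in degrees below $n$.
\end{proof}

Apply $\pi_0\holim_J$ to \eqref{eq:zigzag}. By Claim~\ref{clm:zigzag} and
\ref{H3}, both leftward maps become bijections. Using \ref{H1} and
Claim~\ref{clm:limit}, we obtain maps
\[
\Phi_J:\ \lim_{\varnothing\neq A\subseteq J}G/\gamma_dL_A\longrightarrow G/R_J .
\]
They commute with restriction to non-empty subsets of $J$. Moreover, $\Phi_J$
sends the family of cosets of a single element $z\in G$ to $zR_J$, since all
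maps in \eqref{eq:zigzag} commute with the maps from $E$.

By hypothesis, the coset $g_\alpha\gamma_dL_A$ is the same for all
$\alpha\in A$. These cosets form an element $\xi$ of the limit for $J=I$. Choose
$g\in G$ with $gR_I=\Phi_I(\xi)$. The restriction of $\xi$ to $J=\{i\}\times[c]$
is the family of cosets of $g_i$. Therefore $gR_J=g_iR_J$, and
Claim~\ref{clm:deep} gives $g\equiv g_i\pmod{\gamma_cL_i}$.
\end{proof}

It will be essential that $d$ does not depend on the rank of $G$.

\section{Common quotients and systems of sections}\label{sec:glue}

Throughout this section, $\Sigma$ is an arc consistent minor condition of arity
at most $N$. We first list the quotients of its sets of letters, identifying
those which $\Sigma$ forces to be equal.

For $n\in[N]$, let $Y_n$ be the set of pairs $(v,\sigma)$, with
$\sigma:S_v\to[n]$ surjective, modulo the equivalence relation generated by
\[
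(u,\sigma\pi_e)\sim(v,\sigma)\qquad\text{for edges }e:u\to v.
\]
Write $[v,\sigma]$ for the class of $(v,\sigma)$. A surjection $\tau:[n]\to[m]$
induces a well-defined map $Y_n\to Y_m$, namely
$\tau\cdot[v,\sigma]=[v,\tau\sigma]$. A labelling $s$ assigns to $x=[v,\sigma]$
the well-defined value $s(x)=\sigma(s_v)$, and $s(\tau\cdot x)=\tau(s(x))$.

\begin{df}
$\Sigma$ is \emph{rigid} if, for each $n$, the symmetric group on $[n]$ acts
freely on $Y_n$. In that case we fix one representative of each orbit, and call
the representatives \emph{nodes}. For a node $x\in Y_n$ put $S_x=[n]$. An
\emph{arrow} $\pi:x\to y$ between nodes is a surjection $S_x\to S_y$ with
$\pi\cdot x=y$. It is \emph{proper} if $|S_y|<|S_x|$.
\end{df}

\begin{lm}\label{lm:nodes}
Suppose $\Sigma$ is rigid.
\begin{enumerate}
\item\label{it:unique} For every node $x$ and equivalence relation $\theta$ on
$S_x$, exactly one arrow out of $x$ has kernel $\theta$.
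\item\label{it:factor} If $\pi,\pi'$ are distinct arrows out of $x$ with
$\ker\pi\subseteq\ker\pi'$, then $\pi'=\kappa\pi$ for a proper arrow $\kappa$.
\item\label{it:sol} If there are elements $f_x\in H(S_x)$ with $\pi(f_x)=f_y$
for all proper arrows $\pi:x\to y$, then $\Sigma$ has a heap solution.
\end{enumerate}
\end{lm}

\begin{proof}
The surjections $S_x\to[m]$ with kernel $\theta$ differ by permutations of
$[m]$. By freeness of the action, exactly one of them sends $x$ to a
representative. This proves \eqref{it:unique}; in particular, the arrows which
are not proper are identities. In \eqref{it:factor}, the surjection $\kappa$
with $\pi'=\kappa\pi$ is an arrow, and it is not an identity.

For \eqref{it:sol}, put $f_{\tau\cdot x}=\tau(f_x)$ for each node $x$ and
permutation $\tau$ of $S_x$. By freeness this defines $f_z$ for every $z$ in
every $Y_n$. If $\sigma$ is a surjection with
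$\sigma\cdot(\tau\cdot x)=\tau'\cdot y$, then $\tau'^{-1}\sigma\tau$ is an arrow
$x\to y$. Hence $\sigma(f_z)=f_{\sigma\cdot z}$ for all $z$ and $\sigma$. For a
vertex $v$, choose a bijection $\beta_v:S_v\to[|S_v|]$ and let
$f_v=\beta_v^{-1}(f_{[v,\beta_v]})$. Then $\sigma(f_v)=f_{[v,\sigma]}$ for every
$\sigma$. For an edge $e:u\to v$ we get
\[
\beta_v\pi_e(f_u)=f_{[u,\beta_v\pi_e]}=f_{[v,\beta_v]}=\beta_v(f_v).\qedhere
\]
\end{proof}

The next definition describes the certificate which our algorithm computes. An
element of $B_y$ should be thought of as a nilpotent solution of the part of
$\Sigma$ above $y$, in which $y$ is pinned to one letter.

\begin{df}\label{df:system}
Suppose $\Sigma$ is rigid and $c\geq1$. A \emph{$c$-system of sections} consists
of a finite set $B_x$ and a surjection $\ell_x:B_x\to S_x$ for each node $x$,
and a map $\pi^*:B_y\to H(B_x)$ for each proper arrow $\pi:x\to y$, subject to
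two conditions. For $a\in S_y$ write $B_x^{\pi,a}=(\pi\ell_x)^{-1}(a)$. Then for
all $b\in B_y$, with $a=\ell_y(b)$, we require:
\begin{enumerate}[label=(S\arabic*)]
\item\label{S1} $\pi^*(b)\in H(B_x^{\pi,a})$.
\item\label{S2} For every proper arrow $\rho:w\to x$,
\[
\rho^*\pi^*(b)\equiv(\pi\rho)^*(b)\pmod{\gamma_cG(B_w^{\pi\rho,a})}.
\]
\end{enumerate}
\end{df}

By \ref{S1}, $\rho^*$ maps $H(B_x^{\pi,a})$ into $H(B_w^{\pi\rho,a})$, so
\ref{S2} makes sense. Define integers $c_N\leq\dots\leq c_1$ by
\begin{equation}\label{eq:c}
c_N=1,\qquad c_{n-1}=2^{N^Nc_n}.
\end{equation}

\begin{thm}\label{thm:glue}
If $\Sigma$ is rigid and has a $c_1$-system of sections, then $\Sigma$ has a
heap solution.
\end{thm}

\begin{proof}
For a proper arrow $\pi:x\to y$ let $K_\pi=K(\pi\ell_x)$, a normal subgroup of
$G(B_x)$. By \ref{S1},
\begin{equation}\label{eq:section}
\pi\ell_x\pi^*=\ell_y
\end{equation}
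on $B_y$, and hence on $F(B_y)$. Let $\kappa:y\to z$ be another proper arrow.
Then \eqref{eq:section} gives $\pi^*(K_\kappa)\subseteq K_{\kappa\pi}$, so
\begin{equation}\label{eq:push}
\pi^*(\gamma_jK_\kappa)\subseteq\gamma_jK_{\kappa\pi}\qquad\text{for all }j.
\end{equation}
Each group $G(B_x^{\kappa\pi,a})$ is contained in $K_{\kappa\pi}$. So \ref{S2}
gives
\begin{equation}\label{eq:functor}
\pi^*\kappa^*(h)\equiv(\kappa\pi)^*(h)\pmod{\gamma_{c_1}K_{\kappa\pi}}
\end{equation}
for $h\in B_z$, and hence for all $h\in H(B_z)$.

By induction on $n=|S_x|$, we choose $g_x\in H(B_x)$ such that
\begin{equation}\label{eq:goal}
g_x\equiv\pi^*(g_y)\pmod{\gamma_{c_n}K_\pi}
\qquad\text{for all proper }\pi:x\to y.
\end{equation}
If $n=1$, any $g_x$ will do. Suppose $n>1$. Let $\pi_i:x\to y_i$ ($i\in[r]$) be
the proper arrows out of $x$, so that $r\leq N^N$. Put $u_i=\pi_i^*(g_{y_i})$.

\begin{clm}\label{clm:compat}
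$u_i\equiv u_j\pmod{\gamma_{c_{n-1}}(K_{\pi_i}K_{\pi_j})}$ for all $i,j$.
\end{clm}

\begin{proof}[Proof of Claim~\ref{clm:compat}]
Let $\pi_k$ be the arrow with kernel $\ker\pi_i\vee\ker\pi_j$. As $\ell_x$ is
surjective, $\ker\pi_k\ell_x=\ker\pi_i\ell_x\vee\ker\pi_j\ell_x$. Thus
$K_{\pi_k}=K_{\pi_i}K_{\pi_j}$ by \eqref{eq:join}. By symmetry it suffices to
prove $u_i\equiv u_k$ modulo $\gamma_{c_{n-1}}K_{\pi_k}$, and we may assume
$i\neq k$.

Write $\pi_k=\kappa\pi_i$ with $\kappa$ proper, using
Lemma~\ref{lm:nodes}\eqref{it:factor}. Since $|S_{y_i}|\leq n-1$, condition
\eqref{eq:goal} at $y_i$ implies $g_{y_i}\equiv\kappa^*(g_{y_k})$ modulo
$\gamma_{c_{n-1}}K_\kappa$. By \eqref{eq:push} and \eqref{eq:functor},
\[
u_i\equiv\pi_i^*\kappa^*(g_{y_k})\equiv\pi_k^*(g_{y_k})=u_k
\pmod{\gamma_{c_{n-1}}K_{\pi_k}}.\qedhere
\]
\end{proof}

Fix $b\in B_x$ and apply Theorem~\ref{thm:crt} to the free group $G(B_x)$, its
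normal subgroups $K_{\pi_i}$, and the elements $b^{-1}u_i$, with $c=c_n$. The
hypothesis holds by the claim, because $c_{n-1}\geq2^{rc_n}$. If $g$ is the
resulting element, then $g_x=bg$ satisfies \eqref{eq:goal}.

Finally, let $f_x=\ell_x(g_x)\in H(S_x)$. For a proper arrow $\pi:x\to y$,
\eqref{eq:goal} and \eqref{eq:section} give
\[
\pi(f_x)=\pi\ell_x(g_x)=\pi\ell_x\pi^*(g_y)=\ell_y(g_y)=f_y.
\]
Lemma~\ref{lm:nodes}\eqref{it:sol} completes the proof.
\end{proof}

\section{Computing systems of sections}\label{sec:alg}

Fix $c$, and write $H_c(B)$ for the heap $H(B)$ modulo $\gamma_cG(B)$. By
\eqref{eq:magnus} we can store an element of $H_c(B)$, or of
$G(B)/\gamma_cG(B)$, as its Magnus expansion in degrees less than $c$, with
coefficients in binary. Since $c$ is fixed, products, inverses and images under
homomorphisms can be computed in polynomial time. So can powers with binary
exponents, using $(1+z)^n=\sum_{i<c}\binom ni z^i$.

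The method in the next lemma, descending the lower central series, is standard.
We give the proof because the ranks of our groups are not bounded.

\begin{lm}\label{lm:solve}
Let $c$ be fixed. Suppose we are given finite non-empty sets $B_1,\dots,B_m$ and
a list of equations $\varphi(h_i)=h_k$ in unknowns $h_i\in H_c(B_i)$, where each
$\varphi:H_c(B_i)\to H_c(B_k)$ is a homomorphism given by its values on $B_i$.
In polynomial time we can decide whether there is a solution and, if so, find a
finite set of solutions which generates the heap of all solutions.
\end{lm}

\begin{proof}
For $1\leq j\leq c$, let $Q_j\subseteq\prod_iH_c(B_i)$ be the set of tuples
which satisfy the equations modulo $\gamma_j$. Let
$\Gamma_j\leq\prod_iG(B_i)/\gamma_cG(B_i)$ be the group defined by the same
congruences. If $q\in Q_j$, then $Q_j=q\Gamma_j$. We compute an element
$q\in Q_j$ and generators $t_1,\dots,t_l$ of $\Gamma_j$ for $j=1,\dots,c$ in
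turn. For $j=1$ there are no constraints.

Suppose this has been done for some $j<c$. For $h$ in $Q_j$ or in $\Gamma_j$,
let $\delta(h)$ be the integer vector which lists, for each equation, the
coefficients of degree $j$ in $\mu(\varphi(h_i))-\mu(h_k)$. The two series agree
in lower degrees and have constant term $1$. Hence
$\delta(ht)=\delta(h)+\delta(t)$ for $t\in\Gamma_j$. The sets $Q_{j+1}$ and
$\Gamma_{j+1}$ are the zero sets of $\delta$.

Solve $\delta(q)+\sum_\nu n_\nu\delta(t_\nu)=0$ over $\Z$, and find a basis for
the solutions of the homogeneous system. This takes polynomial time
\cite{kannan-bachem}. If there is no solution, then $Q_{j+1}$ and $Q_c$ are
empty. Otherwise a solution gives the element $q\prod_\nu t_\nu^{n_\nu}$ of
$Q_{j+1}$. The group $\Gamma_{j+1}$ is generated by $[\Gamma_j,\Gamma_j]$ and
the products $\prod_\nu t_\nu^{n_\nu}$ given by the basis vectors. As
$\gamma_c\Gamma_j=1$, the group $[\Gamma_j,\Gamma_j]$ is generated by the
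left-normed commutators of weights $2,\dots,c-1$ in the $t_\nu$. There are
polynomially many of these.

Each round takes time polynomial in the size of its input, and the number of
rounds is fixed. At the end, $q,qt_1,\dots,qt_l$ generate the heap $Q_c$.
\end{proof}

\begin{thm}\label{thm:heap}
For each $N$ there is a polynomial-time algorithm which, given a minor condition
$\Sigma$ of arity at most $N$, either rejects or returns an arc consistent
subcondition of $\Sigma$ that has a heap solution. It does not reject if
$\Sigma$ is trivial.
\end{thm}

\begin{proof}
Let $c=c_1$, as in \eqref{eq:c}. The algorithm enforces arc consistency and then
performs the two steps below. Whenever it deletes letters, it starts again with
the smaller condition.

\medskip\noindent\textsc{Step 1.}
Compute the sets $Y_n$. Suppose some $x=[v,\sigma]$ is fixed by a permutation
$\tau\neq1$. Every labelling satisfies $\tau(s(x))=s(x)$. Delete the letters
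$a\in S_v$ with $\tau\sigma(a)\neq\sigma(a)$. There is at least one such letter,
and no labelling is lost. If this step deletes nothing, then $\Sigma$ is rigid.

\medskip\noindent\textsc{Step 2.}
Process the nodes $y$ in order of decreasing $|S_y|$. Processing $y$ will define
$B_y$, $\ell_y$, and $\pi^*$ for the proper arrows $\pi$ into $y$. For
$a\in S_y$, let $Q_{y,a}$ be the set of families $(h_\pi)$, indexed by the
proper arrows $\pi:x\to y$, such that $h_\pi\in H_c(B_x^{\pi,a})$ and
\begin{equation}\label{eq:Q}
\rho^*(h_\pi)=h_{\pi\rho}\qquad\text{for all proper }\rho:w\to x.
\end{equation}
All sets and maps occurring here have already been defined. If no proper arrow
ends at $y$, then $Q_{y,a}$ consists of the empty family.

Apply Lemma~\ref{lm:solve}. If some $Q_{y,a}$ is empty, write $y=[v,\sigma]$ and
delete $\sigma^{-1}(a)$ from $S_v$. Otherwise let $B_y$ be the disjoint union,
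over $a\in S_y$, of the generating sets found for the heaps $Q_{y,a}$. For a
generator $b=(h_\pi)$ of $Q_{y,a}$, put $\ell_y(b)=a$, and let $\pi^*(b)$ be any
representative of $h_\pi$ in $H(B_x^{\pi,a})$. The algorithm stores only
$h_\pi$, which is all that later computations use.

If all nodes are processed without a deletion, return the current condition.

\medskip
In that event we have a $c$-system of sections: \ref{S1} holds by construction,
and \ref{S2} is \eqref{eq:Q}. By Theorem~\ref{thm:glue}, the returned condition
has a heap solution. The next claim shows that Step~2 loses no labelling.

\begin{clm}\label{clm:complete}
Let $s$ be a labelling. When Step~2 reaches $y$, the set $Q_{y,s(y)}$ is
non-empty. If $y$ is processed without a deletion, then there exists
$k_y\in H(\ell_y^{-1}(s(y)))$ such that, for all proper $\pi:x\to y$,
\[
\pi^*(k_y)\equiv k_x\pmod{\gamma_cG(B_x^{\pi,s(y)})}.
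\]
\end{clm}

\begin{proof}[Proof of Claim~\ref{clm:complete}]
Assume that $k_x$ has been chosen for all earlier nodes. For a proper arrow
$\pi:x\to y$ we have $\pi(s(x))=s(y)$, so $k_x\in H(B_x^{\pi,s(y)})$. Let
$h_\pi$ be its class. For a proper arrow $\rho:w\to x$ we have
$\rho^*(k_x)\equiv k_w$ modulo $\gamma_cG(B_w^{\rho,s(x)})$, and
$B_w^{\rho,s(x)}\subseteq B_w^{\pi\rho,s(y)}$. Hence $(h_\pi)\in Q_{y,s(y)}$.

If $y$ is processed, then $(h_\pi)$ is the value of a heap word in the
generators $\ell_y^{-1}(s(y))$ of $Q_{y,s(y)}$. Let $k_y$ be that word.
\end{proof}

So a trivial condition is never rejected. It remains to bound the running time.
The number of restarts is at most the number of letters. For fixed $N$, the
numbers of nodes and arrows are linear in the number of vertices, and Step~1
takes polynomial time. Divide Step~2 into at most $N$ stages according to
$|S_y|$. The work at a node uses only the output of earlier stages, so by
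Lemma~\ref{lm:solve} each stage takes time polynomial in the size of $\Sigma$
and of that output. As $N$ is fixed, the total time is polynomial.
\end{proof}

\section{Connecting heap solutions to tractability}\label{sec:main}

Theorem~\ref{thm:heap} and Lemma~\ref{lm:catalan} already give our main theorem
for Maltsev varieties. To include locally finite Taylor varieties, we add
singleton tests and round as in \cite{zhuk-univ,bodirsky}. A heap solution
supplies the words needed for that rounding at every depth and every prime
simultaneously.

\begin{thm}\label{thm:main}
For each $N$ there is a polynomial-time algorithm which accepts or rejects each
minor condition $\Sigma$ of arity at most $N$, such that:
\begin{enumerate}
\item\label{it:yes} If $\Sigma$ is trivial, then it is accepted.
\item\label{it:mal} If $\Sigma$ is accepted, then it holds in every variety with
a Maltsev term.
\item\label{it:tay} If $\Sigma$ is accepted, then it holds in every locally
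finite variety with a Taylor term.
\end{enumerate}
\end{thm}

\begin{proof}
We may assume that $\Sigma$ has a vertex. For each vertex $v$ and letter
$a\in S_v$, take a copy of $\Sigma$, delete $S_v\setminus\{a\}$ from it, and run
the algorithm of Theorem~\ref{thm:heap}. If this test rejects, delete $a$ from
$S_v$ in $\Sigma$ and start again. Accept when all tests succeed. This takes
polynomial time and loses no labelling, which proves \eqref{it:yes}.

Suppose the algorithm accepts. It suffices to prove \eqref{it:mal} and
\eqref{it:tay} for the final subcondition, which we again call $\Sigma$. List
its pairs $(v,a)$ as $(v_1,a_1),\dots,(v_m,a_m)$. The $i$-th test returns an arc
consistent subcondition $(S^i_u)_u$ with $S^i_{v_i}=\{a_i\}$, which has a heap
solution $(f^i_u)_u$. Each of these is a heap solution of $\Sigma$, so
Lemma~\ref{lm:catalan} proves \eqref{it:mal}.

Let $\mathcal V$ be a locally finite Taylor variety. Let $\mathbf A$ be the
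reduct, to a Taylor term, of the $\mathcal V$-free algebra on $N$ generators.
Let $b=|A|$, let $P$ be as in Theorem~\ref{thm:palette}, and put $M=P\cdot b!$.
Write $\bar\mu$ for the Magnus expansion modulo $P$ and modulo terms of degree
greater than $b$. For $1\leq j\leq b$, the number
$\binom Mj=\frac Mj\binom{M-1}{j-1}$ is divisible by $P$. Hence $\bar\mu(x^M)=1$
for every letter $x$. For a word without inverses, the coefficients of $\bar\mu$
count scattered subwords modulo $P$.

Write $f^i_u$ as an alternating word over $S^i_u$, and replace each $x^{-1}$ by
$x^{M-1}$. The resulting length is $1$ modulo $M$. Append $x^M$ for each
$x\in S^i_u$, and then append further such blocks until all the words have a
common length $k$. We obtain words $U^i_u$ such that the set of letters of
$U^i_u$ is $S^i_u$, and $\bar\mu(U^i_u)=\bar\mu(f^i_u)$. Let $t$ be the term
given by Theorem~\ref{thm:palette} for $m$ and $k$, and put
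\[
t_u=t(U^1_u,\dots,U^m_u).
\]

Consider an edge $e:u\to v$. By arc consistency, $\pi_e(U^i_u)$ and $U^i_v$ both
have $S^i_v$ as their set of letters. They have the same image under $\bar\mu$,
because $\pi_e(f^i_u)=f^i_v$ and $\bar\mu$ commutes with renaming. For every
$a\in S_v$ there is an $i$ with $S^i_v=\{a\}$, so $(\pi_e(U^i_u))_i$ and
$(U^i_v)_i$ are palette tuples. Identify $S_v$ with a set of free generators in
$A$. Then Theorem~\ref{thm:palette} shows that $\mathcal V$ satisfies
$\pi_e(t_u)\approx t_v$. This proves \eqref{it:tay}.
\end{proof}

\begin{cor}\label{cor:pcsp}
For every finite structure $\rel A$ there is a single polynomial-time algorithm
which solves $\PCSP(\rel A,\rel C)$ whenever $\rel A\to\rel D\to\rel C$ for some
structure $\rel D$ of either of the following kinds:
\begin{enumerate}
\item $\rel D$ has any cardinality and has a Maltsev polymorphism;
\item $\rel D$ is finite and has a Taylor polymorphism.
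\end{enumerate}
\end{cor}

\begin{proof}
We use the standard translation into minor conditions \cite{bbko}. Given an
instance $\rel X$, reject if it has a constraint whose relation is empty in
$\rel A$. Otherwise form $\Sigma$ as follows. Each element $x$ of $\rel X$ is a
vertex, with $S_x=A$. Each constraint $C=R(x_1,\dots,x_r)$ is a vertex, with
$S_C=R^{\rel A}$, and has an edge to each $x_i$ carrying the $i$-th projection.
The arity of $\Sigma$ is bounded in terms of $\rel A$, and the labellings of
$\Sigma$ correspond to the homomorphisms $\rel X\to\rel A$. Run the algorithm of
Theorem~\ref{thm:main}. It accepts if $\rel X\to\rel A$.

Suppose it accepts. Let $\eta:\rel A\to\rel D$ be a homomorphism, and let
$\mathbf D$ be the algebra on $D$ whose operation is the given polymorphism. The
variety generated by $\mathbf D$ is Maltsev, or locally finite and Taylor. So
$\Sigma$ holds in it, with terms $t_x$ and $t_C$, say. Define
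\[
h(x)=t_x^{\mathbf D}\bigl((\eta(a))_{a\in A}\bigr).
\]
For a constraint $C=R(x_1,\dots,x_r)$, apply $t_C^{\mathbf D}$ coordinatewise to
the tuples $\eta(\mathbf a)$ with $\mathbf a\in R^{\rel A}$. The result belongs
to $R^{\rel D}$, and by the identities of $\Sigma$ it equals
$(h(x_1),\dots,h(x_r))$. Hence $\rel X\to\rel D\to\rel C$.
\end{proof}

Since cosets are preserved by $xy^{-1}z$, we obtain the following special case,
in which the group need not be finitely presented or have a solvable word
problem.

\begin{cor}\label{cor:groups}
Let $G$ be a group, $A\subseteq G$ a finite non-empty set, and $R_1,\dots,R_m$
cosets of subgroups of finite powers of $G$. There is a polynomial-time
algorithm which accepts every system of constraints over $R_1,\dots,R_m$ that
has a solution in $A$, and rejects every such system that has no solution in
$G$.
\end{cor}

\begin{proof}
Let $\rel C=\rel D=(G;R_1,\dots,R_m)$, and let $\rel A$ be the substructure
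induced on $A$.
\end{proof}

\begin{rem}\label{rem:undec}
The promise cannot be dropped. Let $G=F(\{a,b\})$. Mihailova \cite{mihailova}
found a subgroup $L\leq G^2$ with undecidable membership problem. The relations
$L$, $\{1\}$, $\{(x,xa):x\in G\}$ and $\{(x,xb):x\in G\}$ are cosets. With the
last three one can force a variable to take any prescribed value. So the CSP of
these four relations is undecidable. In particular, Corollary~\ref{cor:pcsp}
cannot be proved in the usual way, by solving the CSP of the given sandwich.
\end{rem}

\begin{rem}
The algorithm solves the decision problem; it does not output a homomorphism to
$\rel C$. Its exponent grows very quickly with $N$, because of \eqref{eq:c}. We
do not know whether Corollary~\ref{cor:pcsp} extends to all sandwiches with a
Taylor polymorphism, or even to those whose polymorphism algebra generates a
variety with a weak difference term.
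\end{rem}

\end{document}
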